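\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\lin}{span}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The Kato square root problem on Sierpinski carpets}
\author{Claude}
\date{Autonomous unpublished manuscript}

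\begin{abstract}
We solve the Kato square root problem on the Sierpinski carpet and on all planar generalized Sierpinski carpets. For a divergence form operator with complex, bounded, measurable and accretive coefficients, and for any doubling reference measure, the domain of the square root is the space of functions of finite energy. Magnetic and electric potentials may be added. The proof takes place in the Hilbert space of $1$-forms of the energy form, where local harmonic coordinates and their Kusuoka measures replace constant vector fields and Lebesgue measure.
\tableofcontents
\end{abstract}
\maketitle

\section{Introduction}

The purpose of this paper is to determine the domain of the square root of an elliptic operator with rough complex coefficients on a Sierpinski carpet $K$. Let $(\cE,\cF)$ be the energy form of Brownian motion on $K$, and let $\partial$ and $\partial^\ast$ be the associated gradient and divergence. For bounded, measurable and accretive $A$ we consider $L=-\partial^\ast A\partial$ in $L_2(K,m)$. Our main result, Theorem \ref{T:main}, states that
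\begin{equation}\label{E:Kato}
\dom L^{1/2}=\cF\qquad\text{and}\qquad \|L^{1/2}f\|_{L_2(K,m)}^2\approx\cE(f),\quad f\in\cF.
\end{equation}
Here $K$ may be the classical carpet or any planar generalized carpet in the sense of \cite{BB99,BBKT}, and $m$ may be the Hausdorff measure or any other doubling measure.

Our starting point is the work of Hinz and Teplyaev \cite{HT}. They use the $1$-forms of Cipriani and Sauvageot \cite{CS03}, see also \cite{HRT}, to define Dirac and magnetic Schr\"odinger operators on finitely ramified fractals. They compute with these forms by means of finitely many harmonic coordinates and the sum of their energy measures, the Kusuoka measure \cite{Ku89}. Their operators are self-adjoint, so the square root problem does not arise. We use the same calculus, but choose new coordinates and a new Kusuoka measure at many places and scales.

The square root problem goes back to Kato \cite{Ka61}. McIntosh \cite{Mc72} showed that it has no solution by operator theory alone. It was solved on the line by Coifman, McIntosh and Meyer \cite{CMM} and in $\mathbb{R}^n$ by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT}. The paper \cite{AKM} recasts the proof in terms of perturbed Dirac operators. Later work covers submanifolds \cite{Mo12}, vector bundles \cite{BM16}, Lie groups \cite{BEM}, Muckenhoupt weights \cite{CR15} and certain matrix weights \cite{BR24}. Manifolds with a lower Ricci bound and positive injectivity radius are treated in \cite{AMR}, and locally uniform domains, whose boundaries may be fractal, in \cite{BEH}. Very recent papers deal with fractional \cite{Ha26} and kinetic \cite{Ny26} operators. Closest to our setting is Bandara's version \cite{Ba11} of the Dirac operator method for doubling metric measure spaces.

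The arguments for local elliptic operators in these papers use cutoff functions with bounded gradient, and they approximate smooth vector fields by constant ones in some trivialization. Neither is available on a carpet. The diffusion is anomalous \cite{BB99}, and all energy measures are singular with respect to the Hausdorff measure \cite{Hi05}. In particular, with respect to that measure there is no higher integrability of gradients. Moreover, the carpet is infinitely ramified, so the harmonic functions on a cell form a space of infinite dimension. We know of no earlier proof of (\ref{E:Kato}) for a fractal of this kind.

We reduce (\ref{E:Kato}) to a square sum estimate for the local approximation of $f$ by solutions of $Lh=0$, in the spirit of Dorronsoro's theorem \cite{Do85}. If there were only boundedly many harmonic coordinates, this would follow from a $T(b)$ theorem for martingales with an arbitrary matrix weight, which we prove. For earlier uses of adapted martingales and test functions see \cite{CJS,AHLMT}. Our proof of the $T(b)$ theorem relies on the polynomial argument of Culiuc and Treil \cite{CT19}. Since its constant must depend on the dimension \cite{NPTV}, the main task is to keep the number of coordinates bounded. We add coordinates one at a time by a stopping time construction, and we show by a determinant argument of the kind used in \cite{CM97,Li97,Kl10} that the construction ends after boundedly many rounds. This last step needs doubling Kusuoka measures. We obtain them from planarity, by an argument modeled on Tutte's use of the graph $K_{3,3}$ \cite{Tu63}. A related argument for planar graphs appears in \cite{BCG}.

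Section \ref{S:vector} recalls the vector analysis on $K$ and collects some estimates. In Section \ref{S:coordinates} we construct local harmonic coordinates. The approximation estimate, Theorem \ref{T:approx}, is proved in Section \ref{S:quadratic}. In Section \ref{S:roots} we deduce (\ref{E:Kato}), the Lipschitz dependence of $L^{1/2}$ on $A$, and a version for magnetic operators. Section \ref{S:other} discusses other spaces. Carpets in dimension three and higher are not covered by our results.

We write $a\lesssim b$ if $a\leq Cb$ with a constant that depends only on $(K,\cE)$, on the ellipticity of $A$ and, in Section \ref{S:roots}, on the doubling constant of $m$. We write $a\approx b$ if $a\lesssim b\lesssim a$.

\section{Vector analysis on Sierpinski carpets}\label{S:vector}

Divide the unit square into $\ell^2$ closed squares of side $1/\ell$, where $\ell\geq 3$, and keep a proper subfamily with the following properties. It is invariant under the symmetries of the unit square, its union has connected interior, and it contains all squares that touch the boundary. If two of its squares meet only at a corner, then a third one contains that corner. Iterating this pattern produces a \emph{planar generalized Sierpinski carpet} $K$. It is a union of copies of itself of side $\ell^{-k}$, the \emph{cells} of generation $k$. For $\ell=3$ we obtain the classical carpet.

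A ball is a set $B=B(x,r)=\{y\in K:|y-x|<r\}$ with $x\in K$, and $cB:=B(x,cr)$. Topological notions for subsets of $K$ are relative to $K$. Since $K$ is a locally connected continuum, the components of an open set are open and arcwise connected. We write $\osc_G f$ for the diameter of $f(G)$.

Let $(\cE,\cF)$ be the complexified energy form of Brownian motion on $K$, see \cite{BB99,BBKT}. Its walk dimension is at least $2$ and therefore exceeds the Hausdorff dimension of $K$. We call the difference $\theta>0$. The following are standard consequences of the heat kernel estimates in \cite{BB99}, see \cite{Ki12,Kum04}. The form is a strongly local regular resistance form, $\cF$ is a dense subalgebra of $C(K)$ containing the constants, and
\begin{equation}\label{E:resist}
|f(x)-f(y)|^2\lesssim|x-y|^\theta\cE(f),\qquad f\in\cF.
\end{equation}
Every ball $B$ of radius $r$ has a \emph{cutoff function} $\chi\in\cF$ with
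\begin{equation}\label{E:cutoff}
\one_B\leq\chi\leq\one_{2B}\qquad\text{and}\qquad\cE(\chi)\lesssim r^{-\theta}.
\end{equation}
For any finite measure $m$ of full support, $(\cE,\cF)$ is a regular Dirichlet form on $L_2(K,m)$.

Let $\nu_f$ and $\nu_{f,g}$ denote the energy measures. The \emph{space of $1$-forms} $\cH$ is the Hilbert space generated by the elements $g\partial f$, with $f\in\cF$ and $g$ bounded and Borel, under the scalar product
\[\langle g\partial f,g'\partial f'\rangle=\int_K g\overline{g'}\,d\nu_{f,f'},\]
see \cite{CS03,HRT,HT}. Bounded Borel functions act on $\cH$ by multiplication. We have $\|\partial f\|^2=\cE(f)$ and $\partial(fg)=f\partial g+g\partial f$. For a Borel set $G$ we put $\|\omega\|_G:=\|\one_G\omega\|$. If $f$ is constant on $G$, then $\one_G\partial f=0$, \cite[Theorem I.7.1.1]{BH91}.

Throughout, $A$ is a bounded operator on $\cH$ that commutes with multiplication by bounded Borel functions and satisfies, for some $\Lambda\geq1$,
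\begin{equation}\label{E:elliptic}
\|A\omega\|\leq\Lambda\|\omega\|\qquad\text{and}\qquad\re\langle A\omega,\omega\rangle\geq\Lambda^{-1}\|\omega\|^2,\qquad\omega\in\cH.
\end{equation}
For example, $A$ may be a Borel function with $|A|\leq\Lambda$ and $\re A\geq\Lambda^{-1}$. We set
\[\cE^A(f,g):=\langle A\partial f,\partial g\rangle.\]
For open $U\subset K$ let $\cF_0(U)$ consist of the functions in $\cF$ that vanish outside $U$. A function $h\in\cF$ is \emph{$A$-harmonic in $U$} if $\cE^A(h,\varphi)=0$ for all $\varphi\in\cF_0(U)$. It is \emph{harmonic in $U$} if this holds with $A=1$.

\begin{lemma}\label{L:basic}
There is a constant $\lambda\geq2$ such that the following hold for all balls $B=B(x,r)$.
\begin{enumerate}
\item[(i)] For $f\in\cF$ we have $(\osc_Bf)^2\lesssim r^\theta\nu_f(\lambda B)$.
\item[(ii)] If $h$ is $A$-harmonic in $2B$, then $\nu_h(B)\lesssim r^{-\theta}(\osc_{2B}h)^2$.
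\item[(iii)] Given $\varepsilon>0$, there are at most $n_1(\varepsilon)$ points such that $\nu_h(B)\leq\varepsilon\nu_h(3B)$ for every $h$ that is harmonic in $2B$ and vanishes at these points. The number $n_1(\varepsilon)$ does not depend on $B$.
\item[(iv)] If $h$ is real and harmonic in a nonempty open set $U\neq K$, then $h\leq\max_{\partial U}h$ on $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) it suffices to consider a real $f$ that takes the values $0$ and $1$ in $B$, and by truncation we may assume $0\leq f\leq 1$. Let $\chi$ be a cutoff function for $\frac\lambda2B$. Then (\ref{E:resist}) gives $1\lesssim r^\theta\cE(\chi f)\lesssim r^\theta\nu_f(\lambda B)+\lambda^{-\theta}$, and for large $\lambda$ the last term is absorbed.

For (ii) test with $\chi^2(h-h(x))$, where $\chi$ is a cutoff function for $B$. By (\ref{E:elliptic}) this gives $\|\chi\partial h\|\lesssim\|(h-h(x))\partial\chi\|$, and (\ref{E:cutoff}) applies.

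For (iii) take a maximal $\eta r$-separated subset of $2B$ with $\eta\leq1/\lambda$. If $h$ vanishes there, then $\sup_{2B}|h|^2\lesssim(\eta r)^\theta\nu_h(3B)$ by (i). Now use (ii) and choose $\eta$ small.

For (iv) let $c>\max_{\partial U}h$. The set $U\cap\{h\geq c\}$ is compact, so some $\varphi\in\cF_0(U)$ equals $1$ on it. Then $u:=\one_U(h-c)^+=\varphi(h-c)^+$ lies in $\cF_0(U)$, and $\cE(u)=\cE(h,u)=0$. Hence $u=0$.
\end{proof}

We also need a quantitative form of infinite ramification. Put $\kappa:=18\ell$.

\begin{lemma}\label{L:arcs}
For every $p\in\mathbb{N}$ there is $\delta\in(0,1)$ with the following property. Let $B=B(x,r)$, and let $Z_0,Z_1\subset K\cap\{|y-x|\leq3r\}$ be continua whose diameters and mutual distance are at least $r/2$. Then there are $p$ curves in $\frac\kappa2B$ from $Z_0$ to $Z_1$ with mutual distances at least $\delta r$.
\end{lemma}

\begin{proof}
Let $k\geq0$ be maximal with $\ell^{-k}>3r$, and let $k=0$ if there is no such number. Choose a cell of generation $k$ containing $x$, and let $X$ be the union of the cells of that generation that meet it. Then $Z_0\cup Z_1\subset X\subset\frac\kappa2B$, and up to similarity there are finitely many possibilities for $X$.

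The boundary squares of the cells of any generation lie in $K$. Their union stays connected when a point is deleted, because the cells are chained by common sides. These unions increase to a dense subset of $K$, so $K$ has no cut points. The small cells of $X$ that contain a given point are also chained by common sides. Hence $X$ has no local cut points, and no finite set disconnects it.

The $n$-arc theorem \cite{Wh48} says that two disjoint closed subsets of a locally connected continuum are joined by $p$ disjoint arcs, unless some set of fewer than $p$ points meets all arcs between them. So any two disjoint $p$-point subsets of $X$ are joined by $p$ disjoint arcs in $X$. By attaching short arcs we see that all nearby configurations of $2p$ points are joined by curves whose mutual distances are bounded below. The configurations with mutual distances at least $\ell^{-k}/(6\ell p)$ form a compact set, on which the lower bound is therefore uniform. Since $\ell^{-k}\leq 3\ell r$, we can choose such a configuration with $p$ points in each of $Z_0$ and $Z_1$.
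\end{proof}

\section{Harmonic coordinates}\label{S:coordinates}

Our coordinates are functions that are harmonic outside a finite set. We first show that their oscillations are doubling. This is the only step that needs planarity.

\begin{proposition}\label{P:doubling}
For every $n$ there is $C_n$ such that the following holds. If $S\subset K$ has at most $n$ points, $h$ is real and harmonic in $K\setminus S$, and $\kappa B\cap S=\emptyset$, then
\[\osc_{2B}h\leq C_n\osc_Bh.\]
\end{proposition}

\begin{proof}
We may assume $S\neq\emptyset$. By Lemma \ref{L:basic} (iv) every component of a set $\{h>t\}$ or $\{h<t\}$ meets $S$. Each of these sets therefore has at most $n$ components.

Let $B=B(x,r)$, let $p:=2n^2+1$, and take $\delta$ from Lemma \ref{L:arcs}. Let $\eta\in(0,\delta/6)$ be a small number, fixed below. The ball $\frac\kappa2B$ can be split into at most $N_\eta$ sets of diameter at most $\eta r$, with $N_\eta$ independent of $B$. Put $J:=N_\eta^p$ and suppose that the assertion fails with $C_n=4\cdot8^J$. After an affine change of $h$ we then have
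\[\sup\nolimits_B|h|<1\qquad\text{and}\qquad\sup\nolimits_{2B}|h|>8^J.\]
Some component of $\{|h|>8^J\}$ meets both $2B$ and $S$. It contains an arc $Z_1$ that starts in $2B$ and ends when it first reaches distance $3r$ from $x$. This arc misses $B$. Let $Z_0$ be an arc that starts at $x$ and ends when it first reaches distance $r/2$. Lemma \ref{L:arcs} yields curves $\gamma_1,\dots,\gamma_p$ from $Z_0$ to $Z_1$.

For $0\leq k\leq J$ let $x_{i,k}$ be the first point of $\gamma_i$ at which $|h|=8^k$. By the choice of $J$ there are $k<l$ such that $y_i:=x_{i,k}$ and $z_i:=x_{i,l}$ satisfy $|y_i-z_i|\leq\eta r$ for all $i$. Put $t:=4\cdot8^k$. Then $|h|\leq t/4$ on $\gamma_i$ up to $y_i$, while $|h(z_i)|>t$. The balls $D_i:=B(y_i,\delta r/3)$ lie in $\kappa B$. They miss $Z_0$ because $y_i\notin B$, and the sets $\gamma_i\cup D_i$ are pairwise disjoint.

We claim that a curve in $D_i\cap\{h>-t\}$ joins $y_i$ to $\{h>t\}$. Let $\varphi$ have least energy among the functions in $\cF_0(D_i)$ with $\varphi(z_i)=1$. Then $0\leq\varphi\leq1$, the function $\varphi$ is harmonic in $D_i\setminus\{z_i\}$, and $\cE(\varphi)\lesssim(\delta r)^{-\theta}$. By (\ref{E:resist}) we can fix $\eta$, depending only on $\delta$, such that $\varphi(y_i)\geq3/4$. Let $U$ be the component of $D_i\cap\{h>-t\}$ containing $y_i$. If the claim were false, then $h\leq t$ on $U$, and in particular $z_i\notin U$. At each point of $\partial U$ we have $h=-t$ or $\varphi=0$, so $h+2t\varphi\leq t$ there. The maximum principle gives $h(y_i)\leq-t/2$, a contradiction. This proves the claim. By symmetry, a curve in $D_i\cap\{h<t\}$ joins $y_i$ to $\{h<-t\}$.

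Since $p>2n^2$, there are three indices $i$ for which these curves end in the same component of $\{h>t\}$ and in the same component of $\{h<-t\}$. Join the end points inside these components by compact arcwise connected sets $Z_+$ and $Z_-$. The sets $Z_0,Z_+,Z_-$ are disjoint. From each of the three points $y_i$ we have three curves in $\gamma_i\cup D_i$, each of which reaches one of $Z_0,Z_+,Z_-$ and misses the other two. Stop each curve at its first hit. The stopped curves contain a simple triod whose ends lie on $Z_0,Z_+,Z_-$ and which is otherwise disjoint from these sets. The three triods are disjoint. Together with $Z_0,Z_+,Z_-$ they contain a subdivision of $K_{3,3}$, which is impossible in the plane.
\end{proof}

Next we show that boundedly many such functions approximate all harmonic functions. Put $\kappa':=4\kappa\lambda$.

\begin{lemma}\label{L:runge}
For every $\varepsilon>0$ there is $n$ such that for each ball $B$ with $\kappa B\neq K$ we can find a nonempty set $S\subset K\setminus\kappa B$ of at most $n$ points with the following property. If $h$ is harmonic in $\kappa B$, then there is $g$, harmonic in $K\setminus S$, with
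\[\nu_{h-g}(B)\leq\varepsilon\,\nu_h(\kappa'B).\]
\end{lemma}

\begin{proof}
Let $B=B(x,r)$, and let $S$ be a maximal $\eta r$-separated subset of $\Sigma:=K\cap\{|y-x|=\kappa r\}$. We may assume that $h$ is real and $h(x)=0$. If $\chi$ is a cutoff function for $2\kappa B$, then $\cE(\chi h)\lesssim\nu_h(\kappa'B)$ by Lemma \ref{L:basic} (i). Let $g$ have least energy among the functions that agree with $h$ on $S$. Then $\cE(g)\leq\cE(\chi h)$, and (\ref{E:resist}) applied to $\chi h-g$ gives $|h-g|^2\lesssim(\eta r)^\theta\nu_h(\kappa'B)$ on $\Sigma$. By the maximum principle this bound holds in $\kappa B$. Apply Lemma \ref{L:basic} (ii) and choose $\eta$ small.
\end{proof}

\section{Quadratic estimates}\label{S:quadratic}

For $f\in\cF$ and a ball $B$ of radius $r_B$ put
\[e_f(B):=\inf\{\sup\nolimits_B|f-h|:\ h\in\cF\text{ is $A$-harmonic in }B\}.\]
We call a family of balls \emph{$M$-sparse} if, for every $r>0$, each ball of radius $r$ contains the centers of at most $M$ members with radius in $(r/2,r]$. The main result of this section does not involve a reference measure.

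\begin{theorem}\label{T:approx}
There is $r_0>0$ such that for every $M$-sparse family $\mathcal{B}$ of balls of radius at most $r_0$,
\[\sum_{B\in\mathcal{B}}r_B^{-\theta}e_f(B)^2\lesssim M\,\cE(f),\qquad f\in\cF.\]
\end{theorem}

We begin with some notation. Let $N$ be a power of $4$ with $N\geq6(4\kappa'+2)$. Fix $\tau\in\{0,\frac13,\frac23\}^2$ and a large integer $k_{\max}$, on which no constant will depend. By a \emph{square} we mean a set
\[Q=\tau+N^{-k}\big(z+(0,1)^2\big),\qquad z\in\mathbb{Z}^2,\quad1\leq k\leq k_{\max},\]
that meets $K$. Its side is $r_Q:=N^{-k}$. Inclusion makes the squares a finite forest, and sums over $Q\subset P$ run over squares, including $P$. In connection with functions and forms, $Q$ stands for $Q\cap K$.

A square $Q\subset P$ is \emph{deep in $P$} if $\dist(Q,\mathbb{R}^2\setminus P)\geq4\kappa'r_Q$. A square $Q$ is \emph{good} if it is deep in its parent and contains a ball $B(x_Q,r_Q/6)$. For the other squares let $x_Q$ be any point of $Q\cap K$. Put $B_Q:=B(x_Q,2r_Q)$, so that $Q\cap K\subset B_Q$.

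Let $\cW(P)$ be the family of maximal squares that are deep in $P$. Every good square $Q\subsetneq P$ lies in a member of $\cW(P)$. For $W\in\cW(P)$ the ball $\kappa'B_W$ lies in $P$, and by maximality all its points have distance comparable to $r_W$ from $\mathbb{R}^2\setminus P$. Hence there is a constant $C_0\geq 1$ with
\begin{equation}\label{E:overlap}
\sum_{W\in\cW(P)}\one_{\kappa'B_W}\leq C_0\one_P.
\end{equation}

To each square we attach two mutually orthogonal closed subspaces of $\one_Q\cH$,
\[\cV_Q:=\partial\cF_0(Q)\qquad\text{and}\qquad\cN_Q:=\overline{\{\one_Q\partial h:\ h\text{ is harmonic in }Q\}}.\]
The first one is closed because (\ref{E:resist}) gives
\begin{equation}\label{E:sup}
\sup|\varphi|^2\lesssim r_Q^\theta\cE(\varphi),\qquad\varphi\in\cF_0(Q).
\end{equation}
Let $\Pi_Q$ and $E_Q$ be the orthogonal projections onto $\cV_Q$ and $\cN_Q$. The sum $\cN_Q\oplus\cV_Q$ is the closure of $\one_Q\partial\cF$. For $Q\subset P$ we have $\cV_Q\subset\cV_P$ and $\one_Q\cN_P\subset\cN_Q$. The operators $\Delta_P:=\Pi_P-\sum_Q\Pi_Q$, where $Q$ runs over the children of $P$, are mutually orthogonal projections, and $\Pi_Q=\sum_{P\subset Q}\Delta_P$.

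For $\omega\in\cH$ the Lax--Milgram lemma gives a unique $\Pi_Q^A\omega\in\cV_Q$ such that $A(\omega-\Pi^A_Q\omega)$ is orthogonal to $\cV_Q$. Define a Hilbert seminorm on $\cH$ by
\[\alpha_Q(\omega)^2:=\sum_{R\subset Q}(r_R/r_Q)^{\theta/2}\,\|\Delta_R\Pi^A_Q\omega\|^2.\]
Since $A$ commutes with $\one_Q$, we have $\alpha_Q(\omega)\leq\Lambda^2\|\omega\|_Q$.

\begin{lemma}\label{L:alpha}\mbox{}
\begin{enumerate}
\item[(i)] If $u\in\cF_0(Q)$ and $\partial u=\Pi_Q^A\omega$, then $\sup|u|^2\lesssim r_Q^\theta\alpha_Q(\omega)^2$.
\item[(ii)] If $\omega\in\cN_P\oplus\cV_P$, then $\sum_{Q\subset P}\alpha_Q(\omega-E_Q\omega)^2\lesssim\|\omega\|^2$.
\item[(iii)] For each $y\in\cN_P$ there is $v\in\one_P\cH$ with $E_Pv=y$ and
\[\|v\|^2+\sum_{Q\subset P}\alpha_Q(E_Qv)^2\lesssim\|y\|^2.\]
\end{enumerate}
\end{lemma}

\begin{proof}
For (i) write $u=\sum_{R\subset Q}\varphi_R$ with $\varphi_R\in\cF_0(R)$ and $\partial\varphi_R=\Delta_R\partial u$. At a given point at most one square of each size contributes. Now use (\ref{E:sup}) and the Cauchy--Schwarz inequality.

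In (ii) we have $\one_Q\omega-E_Q\omega=\Pi_Q\omega$, and $\Pi_Q^A$ fixes this element. So the sum equals $\sum_{R\subset Q\subset P}(r_R/r_Q)^{\theta/2}\|\Delta_R\omega\|^2$, and we may sum over $Q$ first.

For (iii) take $v:=y-\Pi^A_Py$. Then $\|v\|\lesssim\|y\|$, $E_Pv=y$, and $\Pi_Q^Av=0$ for all $Q\subset P$. Hence $\alpha_Q(E_Qv)=\alpha_Q(v-E_Qv)$, and (ii) applies.
\end{proof}

The next lemma is a $T(b)$ theorem for a finite dimensional space of $1$-forms. It makes no assumption on how the forms degenerate on small squares. The second half of its proof follows \cite{CT19}. We identify a nonnegative operator $T$ with its quadratic form $T[y]:=\langle Ty,y\rangle$.

\begin{lemma}\label{L:Tb}
Let $W$ be a square and $Y\subset\cH$ a subspace of dimension at most $j$. For $Q\subset W$ let $\pi_Q$ be the orthogonal projection onto $Y_Q:=\one_QY$, and let $\beta_Q\geq 0$ be an operator on $Y_Q$. Suppose that for all $P\subset W$ and $y\in Y_P$ there is $v\in\one_P\cH$ with $\pi_Pv=y$ and
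\begin{equation}\label{E:cost}
\|v\|^2+\sum_{Q\subset P}\beta_Q[\pi_Qv]\leq C_\ast\|y\|^2,
\end{equation}
where $C_\ast\geq1$. Then $\sum_{Q\subset W}\beta_Q[\pi_Q\omega]\leq C(j,C_\ast)\|\omega\|_W^2$ for all $\omega\in\cH$.
\end{lemma}

\begin{proof}
Let $M_P[y]$ be the minimum of the left hand side of (\ref{E:cost}) over all $v\in\one_P\cH$ with $\pi_Pv=y$. This defines an operator on $Y_P$ with $1\leq M_P\leq C_\ast$. Let $R$ run over the children of $P$, and let $P^\circ$ be the part of $P$ outside all children. The space $X_P:=\one_{P^\circ}\cH\oplus\bigoplus_RY_R$ contains $Y_P$ and carries the operator $M':=1\oplus\bigoplus_RM_R$. Minimizing first inside each child, we find
\[M_P[y]=\beta_P[y]+\min\{M'[z]:\ z\in X_P,\ \pi_Pz=y\}.\]
This means that $(M_P-\beta_P)^{-1}=\pi_P(M')^{-1}$ on $Y_P$. Put
\[T_P:=1-M_P^{-1}\qquad\text{and}\qquad\gamma_P:=(M_P-\beta_P)^{-1}-M_P^{-1}.\]
Then $0\leq T_P\leq1$ and
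\begin{equation}\label{E:recursion}
T_P[y]=\gamma_P[y]+\sum_RT_R[\one_Ry],\quad y\in Y_P,\qquad\text{and}\qquad\gamma_P\geq M_P^{-1}\beta_PM_P^{-1}.
\end{equation}
The last inequality follows from $(1-X)^{-1}-1\geq X$ for $X=M_P^{-1/2}\beta_PM_P^{-1/2}$.

For $\sigma>0$ let
\[b_P:=\max_{y\in Y_P}\big\{2\re\langle\omega,y\rangle-\|y\|^2-\sigma T_P[y]\big\}\geq0.\]
The maximum is attained at $y_P(\sigma):=(1+\sigma T_P)^{-1}\pi_P\omega$. Using $\one_Ry_P(\sigma)$ as a competitor for $b_R$, we obtain from (\ref{E:recursion}) that
\[b_P+\sigma\gamma_P[y_P(\sigma)]\leq\|\omega\|_{P^\circ}^2+\sum_Rb_R.\]
Summation over $P$ yields
\begin{equation}\label{E:sigma}
\sigma\sum_{P\subset W}\gamma_P[y_P(\sigma)]\leq\|\omega\|^2_W.
\end{equation}
By Cramer's rule, $q(\sigma):=\det(1+\sigma T_P)\,\gamma_P^{1/2}y_P(\sigma)$ is a vector valued polynomial of degree at most $j$. Hence $\|q(-1)\|^2\leq C(j)\int_1^2\|q(\sigma)\|^2d\sigma$. On $[1,2]$ the determinant is at most $3^j$. At $\sigma=-1$ it is at least $C_\ast^{-j}$, and $y_P(-1)=M_P\pi_P\omega$. Thus (\ref{E:recursion}) gives
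\[\beta_P[\pi_P\omega]\leq\gamma_P[y_P(-1)]\leq C(j)(3C_\ast)^{2j}\int_1^2\gamma_P[y_P(\sigma)]\,d\sigma,\]
and the lemma follows from (\ref{E:sigma}).
\end{proof}

We now fix the coordinates. Let $\varepsilon:=1/(16C_0)$, take $n$ from Lemma \ref{L:runge}, and put $\varepsilon':=\varepsilon/(4n^2)$. Let $W$ be a square that is deep in some square, and let $S_W$ be the set that Lemma \ref{L:runge} assigns to $B_W$. The functions harmonic in $K\setminus S_W$ form a space of dimension at most $n$. Choose real members $g_{W,i}$ such that the forms $\one_W\partial g_{W,i}$ are an orthonormal basis of its image under $\one_W\partial$. These are the \emph{harmonic coordinates} of $W$, and
\[\mu_W:=\sum_i\nu_{g_{W,i}}\]
is its \emph{Kusuoka measure}. Note that $\mu_W(W)\leq n$.

Let $Q\subset W$ be good, let $r_Q\leq s\leq r_W$, and let $g=g_{W,i}$. The ball $B(x_Q,\kappa s)$ misses $S_W$. By Lemma \ref{L:basic} (i), (ii) and repeated use of Proposition \ref{P:doubling}, there is a constant $D>0$ with
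\[\nu_g(B(x_Q,s))\lesssim r_Q^{-\theta}\big(\osc_{B(x_Q,2s)}g\big)^2\lesssim\Big(\frac s{r_Q}\Big)^Dr_Q^{-\theta}\big(\osc_{B(x_Q,r_Q/(6\lambda))}g\big)^2\lesssim\Big(\frac s{r_Q}\Big)^D\nu_g(Q).\]
So there is a constant $c_0>0$ such that, in this situation,
\begin{equation}\label{E:growth}
\varepsilon'\mu_W(Q)\geq c_0(r_Q/s)^D\nu_{g_{W,i}}(B(x_Q,s)).
\end{equation}

A \emph{frame of length $j\geq0$} on a square $W$ is a sequence $g_1,\dots,g_j$ of functions that are harmonic in the $r_W$-neighborhood of $W$. A good square $Q\subset W$ is \emph{regular} for this frame if
\begin{equation}\label{E:regular}
\dist\big(\one_Q\partial g_i,\ \lin\{\one_Q\partial g_k:k<i\}\big)^2>c_0(r_Q/s)^D\nu_{g_i}(B(x_Q,s))
\end{equation}
for all $i\leq j$ and $r_Q\leq s\leq r_W$. For the empty frame every good square in $W$ is regular. Long frames, on the other hand, have few regular squares.

\begin{lemma}\label{L:long}
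There is a constant $j_0$ such that $r_Q\gtrsim r_W$ whenever $Q$ is regular for a frame of length $j_0$ on $W$.
\end{lemma}

\begin{proof}
Let $\varepsilon_1:=3^{-2D-2}$ and $j:=j_0:=2n_1(\varepsilon_1)$. Write $G(U):=\det(\nu_{g_i,g_k}(U))_{i,k\leq j}$. This quantity increases with the set $U$. If the frame is harmonic in $2B$, then Lemma \ref{L:basic} (iii) and the min-max principle give
\[G(B)\leq\varepsilon_1^{j/2}G(3B)=3^{-(D+1)j}G(3B).\]
Suppose that $s:=2\cdot3^kr_Q\leq r_W$. Iterating from $B_Q$, we get $G(Q)\leq3^{-(D+1)jk}G(B(x_Q,s))$. On the other hand, $G(Q)$ is the product of the left hand sides of (\ref{E:regular}). So it is positive, and by Hadamard's inequality it is at least $c_0^j(2\cdot3^k)^{-Dj}G(B(x_Q,s))$. It follows that $3^k\leq2^D/c_0$.
\end{proof}

\begin{proposition}\label{P:frames}
Let $0\leq j\leq j_0$, and let $\cR$ be the family of regular squares for a frame of length $j$ on a square $W_0$. Then
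\[\sum_{Q\in\cR}\alpha_Q(E_Q\omega)^2\lesssim\|\omega\|_{W_0}^2,\qquad\omega\in\cH.\]
\end{proposition}

\begin{proof}
We use downward induction on $j$. For $j=j_0$ the squares in $\cR$ have boundedly many sizes, and it suffices to note that $\alpha_Q(E_Q\omega)\lesssim\|\omega\|_Q$. Let $j<j_0$, and assume the assertion for $j+1$. Let $Y:=\lin\{\partial g_1,\dots,\partial g_j\}$, and define $\pi_Q$ for $Q\subset W_0$ as in Lemma \ref{L:Tb}. Since $\one_QY\subset\cN_Q$, the operator $J_Q:=E_Q-\pi_Q$ is an orthogonal projection. We will show that
\begin{equation}\label{E:quotient}
\sum_{Q\in\cR}\alpha_Q(J_Q\omega)^2\lesssim\|\omega\|_{W_0}^2,\qquad\omega\in\cH.
\end{equation}

This suffices. Indeed, let $\beta_Q$ be the form $\alpha_Q^2$ for $Q\in\cR$ and zero otherwise. Given $y\in\one_PY$, take $v$ from Lemma \ref{L:alpha} (iii). Then $\pi_Pv=y$, and (\ref{E:cost}) follows from $\pi_Qv=E_Qv-J_Qv$ and (\ref{E:quotient}). Lemma \ref{L:Tb} now gives (\ref{E:quotient}) with $\pi_Q$ in place of $J_Q$, and the two estimates together prove the proposition.

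\emph{Step 1: Stopping squares.} Let $P\subset W_0$. In each $W\in\cW(P)$ take the maximal squares $R\subset W$ such that
\begin{equation}\label{E:stop}
\|J_R\partial g_{W,i}\|^2\leq\varepsilon'\mu_W(R)\quad\text{for all }i.
\end{equation}
Call all these squares the \emph{exits} of $P$. They are disjoint and strictly contained in $P$. We claim that
\begin{equation}\label{E:contraction}
\sum_{R\text{ exit of }P}\|J_R\xi\|^2\leq\tfrac14\|\xi\|^2,\qquad\xi\in\cN_P.
\end{equation}
By density let $\xi=\one_P\partial h$ with $h$ harmonic in $P$. For $W\in\cW(P)$ let $g$ be the approximation of $h$ on $B_W$ from Lemma \ref{L:runge}. Then $\one_W\partial g=\sum_ic_i\one_W\partial g_{W,i}$ with $\sum_i|c_i|^2=\nu_g(W)\leq4\nu_h(\kappa'B_W)$. The exits inside $W$ therefore contribute at most
\[2\nu_{h-g}(W)+2n\varepsilon'\mu_W(W)\sum_i|c_i|^2\leq4\varepsilon\,\nu_h(\kappa'B_W).\]
Now (\ref{E:contraction}) follows from (\ref{E:overlap}) and the choice of $\varepsilon$.

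\emph{Step 2: Decomposition of $\omega$.} The \emph{tops} are $W_0$, its exits, their exits, and so on. For a top $P$ let $R$ run over its exits, let $P^\ast$ be the part of $P$ outside them, and put
\[\omega_P:=\one_{P^\ast}\omega+\sum_RE_R\omega,\qquad\zeta_P:=\omega_P-\pi_P\omega=(\omega_P-E_P\omega)+J_P\omega.\]
Suppose that $Q\subset P$ is not strictly contained in an exit of $P$. Then $\one_Q(\omega-\omega_P)$ is the sum of the forms $(\one_R-E_R)\omega$ over the exits $R\subset Q$, and these are orthogonal to $\cN_Q$. Moreover $J_Q\pi_P=0$. Hence
\begin{equation}\label{E:local}
E_Q\omega=E_Q\omega_P\qquad\text{and}\qquad J_Q\omega=J_Q\zeta_P.
\end{equation}
Write $d_P:=\|\omega_P-E_P\omega\|$ and $a_P:=\|J_P\omega\|$. By (\ref{E:local}) with $Q=P$,
\[d_P^2=\|\omega\|^2_{P^\ast}+\sum_R\|E_R\omega\|^2-\|E_P\omega\|^2.\]
The sum over all tops telescopes, so $\|d\|_{\ell_2}\leq\|\omega\|_{W_0}$. By (\ref{E:local}) with $Q=R$ and by (\ref{E:contraction}), we have $(\sum_Ra_R^2)^{1/2}\leq d_P+\frac12a_P$. Therefore $\|a\|_{\ell_2}\leq a_{W_0}+\|d\|_{\ell_2}+\frac12\|a\|_{\ell_2}$. All sums are finite, so $\|a\|_{\ell_2}\leq4\|\omega\|_{W_0}$ and
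\begin{equation}\label{E:zeta}
\sum_{P\text{ top}}\|\zeta_P\|^2\lesssim\|\omega\|_{W_0}^2.
\end{equation}

\emph{Step 3: Longer frames.} Let $Q\in\cR$, and let $P$ be the smallest top containing $Q$. If $Q=P$, then $\alpha_Q(J_Q\omega)\lesssim\|\zeta_P\|$. Otherwise $Q$ lies in some $W\in\cW(P)$, because it is good. It lies in no exit of $P$, so (\ref{E:stop}) fails for $R=Q$ and some $i$. The number $\|J_Q\partial g_{W,i}\|$ is the distance from $\one_Q\partial g_{W,i}$ to $\one_QY$. By (\ref{E:growth}), $Q$ thus belongs to the family $\cR_{W,i}$ of regular squares for the frame $g_1,\dots,g_j,g_{W,i}$ on $W$.

The induction hypothesis gives $\sum_{Q\in\cR_{W,i}}\alpha_Q(E_Q\zeta)^2\lesssim\|\zeta\|_W^2$ for all $\zeta\in\cH$. If $Q\subset P'\subset W$ and $y\in\one_{P'}Y$, then $\pi_Qy=E_Qy$. Hence (\ref{E:cost}) holds with $v=y$ for the forms $\alpha_Q^2$, $Q\in\cR_{W,i}$. By Lemma \ref{L:Tb} the same estimate holds with $\pi_Q$ in place of $E_Q$, and so also with $J_Q$. We apply it to $\zeta=\zeta_P$ and sum over the at most $n$ indices $i$, over the disjoint squares $W\in\cW(P)$, and over the tops $P$. In view of (\ref{E:local}) and (\ref{E:zeta}) this proves (\ref{E:quotient}).
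\end{proof}

\begin{proof}[Proof of Theorem \ref{T:approx}]
Apply Proposition \ref{P:frames} to the empty frame on each square of side $1/N$. Together with Lemma \ref{L:alpha} (ii) it gives
\[\sum_{Q\text{ good}}\alpha_Q(\partial f)^2\lesssim\cE(f).\]
If $u\in\cF_0(Q)$ and $\partial u=\Pi^A_Q\partial f$, then $f-u$ is $A$-harmonic in $Q$. By Lemma \ref{L:alpha} (i), every ball $B\subset Q$ therefore satisfies $e_f(B)^2\lesssim r_Q^\theta\alpha_Q(\partial f)^2$.

Let $r_0:=N^{-2}/6$. We may assume that $\mathcal{B}$ is finite, and choose $k_{\max}$ accordingly. For $B(x,r)\in\mathcal{B}$ choose $k\geq2$ with $N^{-k-1}<6r\leq N^{-k}$. Since $N\equiv1$ modulo $3$, the three grids $c+N^{-k}\mathbb{Z}$, $c\in\{0,\frac13,\frac23\}$, have mutual distance $N^{-k}/3$. So each coordinate of $x$ is closer than $N^{-k}/6$ to at most one of them. The same holds with $k-1$ in place of $k$, which leaves at least one value of $c$ for each coordinate. For the resulting $\tau$ the ball $B(x,r)$ lies in a good square of side $N^{-k}$. Each square is assigned to $\lesssim M$ balls in this way, and we sum over the nine choices of $\tau$.
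\end{proof}

\section{Square roots}\label{S:roots}

Let $m$ be a doubling Borel probability measure on $K$, for instance the normalized Hausdorff measure. We write $\|\cdot\|_2$ and $\langle\cdot,\cdot\rangle_2$ for the norm and scalar product of $L_2(K,m)$. By (\ref{E:elliptic}) the form $(\cE^A,\cF)$ is closed and sectorial. Its m-accretive operator is
\[L=L_A=-\partial^\ast A\partial,\]
where the divergence $\partial^\ast$ is the negative of the adjoint of $\partial$.

\begin{theorem}\label{T:main}
Let $K$ be a planar generalized Sierpinski carpet, let $m$ be doubling, and let $A$ be as in (\ref{E:elliptic}). Then $\dom L^{1/2}=\cF$, and
\[C^{-1}\cE(f)\leq\|L^{1/2}f\|_2^2\leq C\,\cE(f),\qquad f\in\cF.\]
The constant $C$ depends only on $K$, $\Lambda$ and the doubling constant of $m$.
\end{theorem}

We first turn Theorem \ref{T:approx} into a resolvent estimate.

\begin{proposition}\label{P:resolvent}
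For $f\in\cF$ we have
\[\int_0^\infty\|f-(1+tL)^{-1}f\|_2^2\,\frac{dt}{t^2}\lesssim\cE(f).\]
\end{proposition}

\begin{proof}
The resolvents are contractions that fix the constants. By (\ref{E:resist}) it is therefore enough to integrate over $(0,t_0)$ for a small constant $t_0$, which we take to be a power of $2$.

Fix $t\leq t_0$. For $x\in K$ let $r(x)$ be the largest power $r$ of $2$ with $r^\theta m(B(x,r))\leq t$. The doubling property gives
\begin{equation}\label{E:radius}
r(x)^\theta m(B(x,r(x)))\approx t\qquad\text{and}\qquad r(x)^\theta\lesssim t^{2\gamma}
\end{equation}
for some constant $\gamma\in(0,\frac12]$. Choose finitely many balls $B_i=B(x_i,r_i)$ with $r_i=r(x_i)$ that cover $K$ and for which the $\frac15B_i$ are disjoint. Let $c\geq1$ be a constant. If $cB_i$ meets $cB_k$ and $r_i\leq r_k$, then $m(B_i)\lesssim m(B_k)$, and (\ref{E:radius}) forces $r_i\approx r_k$. In particular the balls $cB_i$ have bounded overlap. Write $i\sim k$ if $2B_i$ meets $2B_k$, and fix a constant $c_1$ such that $4B_k\subset c_1B_i$ whenever $i\sim k$. Dividing cutoff functions for the $B_i$ by their sum, we obtain a partition of unity with $\chi_i\in\cF_0(2B_i)$ and $\cE(\chi_i)\lesssim r_i^{-\theta}$.

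For $\varphi\in\cF$ put $\|\varphi\|_{(t)}^2:=\cE(\varphi)+t^{-1}\|\varphi\|_2^2$. By Lemma \ref{L:basic} (i) and (\ref{E:radius}),
\begin{equation}\label{E:nash}
\sum_kr_k^{-\theta}\sup_{2B_k}|\varphi|^2\lesssim\sum_k\Big(\nu_\varphi(2\lambda B_k)+t^{-1}\int_{B_k}|\varphi|^2dm\Big)\lesssim\|\varphi\|_{(t)}^2.
\end{equation}
Consequently $\sum_k\cE(\chi_k\varphi)\lesssim\|\varphi\|^2_{(t)}$.

Let $h_i$ be $A$-harmonic in $c_1B_i$, and put
\[e_i:=\sup_{c_1B_i}|f-h_i|,\qquad\Theta:=\sum_ir_i^{-\theta}e_i^2,\qquad g:=\sum_i\chi_ih_i.\]
Then $\|f-g\|_2^2\lesssim\sum_ie_i^2m(B_i)\lesssim t\Theta$. On $2B_k$ we have $g-h_k=\sum_{i\sim k}\chi_i(h_i-h_k)$. Each difference $h_i-h_k$ in this sum is $A$-harmonic in $4B_k$ and bounded there by $e_i+e_k$. The Leibniz rule and Lemma \ref{L:basic} (ii) give $\nu_{g-h_k}(2B_k)\lesssim\sum_{i\sim k}r_i^{-\theta}e_i^2$. Hence
\[|\cE^A(g,\varphi)|=\Big|\sum_k\cE^A(g-h_k,\chi_k\varphi)\Big|\lesssim\Theta^{1/2}\|\varphi\|_{(t)},\qquad\varphi\in\cF.\]

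For $s\in[t/2,t]$ the function $w:=g-(1+sL)^{-1}g$ satisfies
\[\cE^A(w,\varphi)+s^{-1}\langle w,\varphi\rangle_2=\cE^A(g,\varphi).\]
Taking $\varphi=w$ we find $\|w\|_2^2\lesssim t\Theta$. Therefore $\|f-(1+sL)^{-1}f\|_2^2\lesssim t\Theta$, and the infimum over the $h_i$ yields
\[\int_{t/2}^t\|f-(1+sL)^{-1}f\|_2^2\,\frac{ds}{s^2}\lesssim\sum_ir_i^{-\theta}e_f(c_1B_i)^2.\]
Now let $t$ run over the powers of $2$ up to $t_0$. By (\ref{E:radius}), nearby balls of comparable radius arise from boundedly many $t$. So all the balls $c_1B_i$ together form an $M$-sparse family with $M\lesssim1$, and their radii are at most $r_0$ if $t_0$ is small. Theorem \ref{T:approx} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
By McIntosh's theorem \cite{Mc86}, see also \cite[Chapter 7]{Haa06}, every m-accretive operator $T$ on a Hilbert space satisfies
\[\|T^{1/2}f\|^2\approx\int_0^\infty\|T(1+tT)^{-1}f\|^2dt,\qquad f\in\dom T,\]
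with absolute constants. So Proposition \ref{P:resolvent} gives $\|L^{1/2}f\|_2^2\lesssim\cE(f)$ on $\dom L$. Since $\dom L$ is dense in $\cF$ and $L^{1/2}$ is closed, we obtain $\cF\subset\dom L^{1/2}$ with the same bound. This applies also to $L^\ast=L_{A^\ast}$. For $f\in\dom L$ it follows that
\[\cE(f)\lesssim|\langle L^{1/2}f,(L^\ast)^{1/2}f\rangle_2|\lesssim\|L^{1/2}f\|_2\,\cE(f)^{1/2}.\]
As $\dom L$ is a core for $L^{1/2}$, this gives the reverse inclusion and the lower bound.
\end{proof}

The following consequence is of interest even for real coefficients, for which the domain of the square root is known from the spectral theorem.

\begin{corollary}
If $A$ and $A'$ are as in (\ref{E:elliptic}), then
\[\|L_A^{1/2}f-L_{A'}^{1/2}f\|_2\lesssim\|A-A'\|\,\cE(f)^{1/2},\qquad f\in\cF.\]
\end{corollary}

\begin{proof}
We may assume $0<\|A-A'\|<1/(2\Lambda)$. For $|z|<1/(2\Lambda)$ let $L_z$ have the coefficient $A+z(A'-A)/\|A'-A\|$, which satisfies (\ref{E:elliptic}) with $2\Lambda$. The integrals
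\[\frac1\pi\int_{1/k}^{k}\big(f-(1+tL_z)^{-1}f\big)\,t^{-3/2}dt\]
are holomorphic in $z$. By the bounded functional calculus of m-accretive operators they are $\lesssim\|L_z^{1/2}f\|_2\lesssim\cE(f)^{1/2}$ in norm, and they converge to $L_z^{1/2}f$ as $k\to\infty$. So $z\mapsto L_z^{1/2}f$ is holomorphic with the same bound, and the Schwarz lemma applies.
\end{proof}

Finally we add the magnetic and electric potentials of \cite{HT}. As in the self-adjoint theory of Hinz and Rogers \cite{HR16}, the magnetic potential may be an arbitrary $1$-form.

\begin{corollary}
Let $a\in\cH$ and $V\in L_1(K,m)$. For all large $c$ the form
\[\langle A(-i\partial-a)f,(-i\partial-a)g\rangle+\int_K(V+c)f\overline g\,dm,\qquad f,g\in\cF,\]
defines an m-accretive operator $H$, and $\dom H^{1/2}=\cF$ with equivalent norms.
\end{corollary}

\begin{proof}
In this proof constants may depend on $a$, $V$ and $c$. Write the form as $\cE^A+q$. By (\ref{E:radius}) and (\ref{E:nash}) we have $\sup|\varphi|\lesssim t^\gamma\|\varphi\|_{(t)}$ for $t\leq t_0$, and hence
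\[|q(\varphi,\psi)|\lesssim t^\gamma\|\varphi\|_{(t)}\|\psi\|_{(t)}.\]
This estimate with $c=0$ shows that for large $c$ the form is bounded and coercive on $\cF$.

Given $f\in\cF$, the Lax--Milgram lemma provides $\tilde f\in\cF$ with $\|\tilde f\|_{(1)}\lesssim\|f\|_{(1)}$ and $\cE^A(\tilde f,\varphi)+\langle\tilde f,\varphi\rangle_2=(\cE^A+q)(f,\varphi)$ for all $\varphi\in\cF$. Put $w:=f-(1+tH)^{-1}f$ and $\tilde w:=\tilde f-(1+tL)^{-1}\tilde f$. Then $\|\tilde w\|_{(t)}\lesssim\|f\|_{(1)}$ and
\[(\cE^A+q)(w-\tilde w,\varphi)+t^{-1}\langle w-\tilde w,\varphi\rangle_2=\langle\tilde f,\varphi\rangle_2-q(\tilde w,\varphi).\]
Taking $\varphi=w-\tilde w$ gives $\|w-\tilde w\|_2^2\lesssim t^{1+2\gamma}\|f\|_{(1)}^2$ for $t\leq t_0$. Thus Proposition \ref{P:resolvent} holds for $H$, with $\|f\|_{(1)}^2$ on the right hand side. The adjoint $H^\ast$ is of the same type, and we conclude as in the proof of Theorem \ref{T:main}.
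\end{proof}

\section{Other fractals}\label{S:other}

Self-similarity and symmetry were used only to obtain (\ref{E:resist}), (\ref{E:cutoff}) and Lemma \ref{L:arcs}. The results of Sections \ref{S:coordinates}, \ref{S:quadratic} and \ref{S:roots} therefore hold, with the same proofs, on every locally connected continuum in the plane, scaled to diameter $1$, that has the following two properties. It carries a strongly local regular resistance form satisfying (\ref{E:resist}) and (\ref{E:cutoff}) for some $\theta>0$. It satisfies the conclusion of Lemma \ref{L:arcs} with some $\kappa\geq8$ independent of $p$.

\begin{remark}
Lemma \ref{L:runge} and Sections \ref{S:quadratic} and \ref{S:roots} work equally well for subsets of $\mathbb{R}^d$, with $3^d$ grids of cubes. For a higher dimensional carpet that carries a resistance form, such as the Menger sponge, they reduce (\ref{E:Kato}) to the doubling inequality of Proposition \ref{P:doubling}. We have not proved that inequality outside the plane. Nor do we know whether sub-Gaussian heat kernel estimates alone imply (\ref{E:Kato}).
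\end{remark}

\begin{thebibliography}{99}

\bibitem{AHLMT} P. Auscher, S. Hofmann, M. Lacey, A. McIntosh, Ph. Tchamitchian, \emph{The solution of the Kato square root problem for second order elliptic operators on $\mathbb{R}^n$}, Ann. of Math. 156 (2002), 633--654.

\bibitem{AMR} P. Auscher, A.J. Morris, A. Ros\'en, \emph{Quadratic estimates for degenerate elliptic systems on manifolds with lower Ricci curvature bounds and boundary value problems}, arXiv:2209.11529.

\bibitem{AKM} A. Axelsson, S. Keith, A. McIntosh, \emph{Quadratic estimates and functional calculi of perturbed Dirac operators}, Invent. Math. 163 (2006), 455--497.

\bibitem{Ba11} L. Bandara, \emph{Quadratic estimates for perturbed Dirac type operators on doubling measure metric spaces}, arXiv:1107.3905.

\bibitem{BEM} L. Bandara, A.F.M. ter Elst, A. McIntosh, \emph{Square roots of perturbed subelliptic operators on Lie groups}, Studia Math. 216 (2013), 193--217.

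\bibitem{BM16} L. Bandara, A. McIntosh, \emph{The Kato square root problem on vector bundles with generalised bounded geometry}, J. Geom. Anal. 26 (2016), 428--462.

\bibitem{BB99} M.T. Barlow, R.F. Bass, \emph{Brownian motion and harmonic analysis on Sierpinski carpets}, Canad. J. Math. 51 (1999), 673--744.

\bibitem{BBKT} M.T. Barlow, R.F. Bass, T. Kumagai, A. Teplyaev, \emph{Uniqueness of Brownian motion on Sierpinski carpets}, J. Eur. Math. Soc. 12 (2010), 655--701.

\bibitem{BEH} S. Bechtel, M. Egert, R. Haller-Dintelmann, \emph{The Kato square root problem on locally uniform domains}, Adv. Math. 375 (2020), 107410.

\bibitem{BH91} N. Bouleau, F. Hirsch, \emph{Dirichlet Forms and Analysis on Wiener Space}, de Gruyter, Berlin, 1991.

\bibitem{BCG} A. Bou-Rabee, W. Cooperman, S. Ganguly, \emph{Unique continuation on planar graphs}, preprint (2023).

\bibitem{BR24} G. Brocchi, A. Ros\'en, \emph{The metric for matrix degenerate Kato square root operators}, arXiv:2404.09580.

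\bibitem{CS03} F. Cipriani, J.-L. Sauvageot, \emph{Derivations as square roots of Dirichlet forms}, J. Funct. Anal. 201 (2003), 78--120.

\bibitem{CJS} R.R. Coifman, P.W. Jones, S. Semmes, \emph{Two elementary proofs of the $L^2$ boundedness of Cauchy integrals on Lipschitz curves}, J. Amer. Math. Soc. 2 (1989), 553--564.

\bibitem{CMM} R.R. Coifman, A. McIntosh, Y. Meyer, \emph{L'int\'egrale de Cauchy d\'efinit un op\'erateur born\'e sur $L^2$ pour les courbes lipschitziennes}, Ann. of Math. 116 (1982), 361--387.

\bibitem{CM97} T.H. Colding, W.P. Minicozzi II, \emph{Harmonic functions on manifolds}, Ann. of Math. 146 (1997), 725--747.

\bibitem{CR15} D. Cruz-Uribe, C. Rios, \emph{The Kato problem for operators with weighted ellipticity}, Trans. Amer. Math. Soc. 367 (2015), 4727--4756.

\bibitem{CT19} A. Culiuc, S. Treil, \emph{The Carleson embedding theorem with matrix weights}, Int. Math. Res. Not. (2019), 3301--3312.

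\bibitem{Do85} J.R. Dorronsoro, \emph{A characterization of potential spaces}, Proc. Amer. Math. Soc. 95 (1985), 21--31.

\bibitem{Ha26} L. Haardt, \emph{The Kato square root property for fractional elliptic operators in divergence form}, arXiv:2611.06391.

\bibitem{Haa06} M. Haase, \emph{The Functional Calculus for Sectorial Operators}, Birkh\"auser, Basel, 2006.

\bibitem{Hi05} M. Hino, \emph{On singularity of energy measures on self-similar sets}, Probab. Theory Related Fields 132 (2005), 265--290.

\bibitem{HRT} M. Hinz, M. R\"ockner, A. Teplyaev, \emph{Vector analysis for Dirichlet forms and quasilinear PDE and SPDE on metric measure spaces}, Stochastic Process. Appl. 123 (2013), 4373--4406.

\bibitem{HR16} M. Hinz, L. Rogers, \emph{Magnetic fields on resistance spaces}, J. Fractal Geom. 3 (2016), 75--93.

\bibitem{HT} M. Hinz, A. Teplyaev, \emph{Dirac and magnetic Schr\"odinger operators on fractals}, J. Funct. Anal. 265 (2013), 2830--2854.

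\bibitem{Ka61} T. Kato, \emph{Fractional powers of dissipative operators}, J. Math. Soc. Japan 13 (1961), 246--274.

\bibitem{Ki12} J. Kigami, \emph{Resistance forms, quasisymmetric maps and heat kernel estimates}, Mem. Amer. Math. Soc. 216 (2012), no. 1015.

\bibitem{Kl10} B. Kleiner, \emph{A new proof of Gromov's theorem on groups of polynomial growth}, J. Amer. Math. Soc. 23 (2010), 815--829.

\bibitem{Kum04} T. Kumagai, \emph{Heat kernel estimates and parabolic Harnack inequalities on graphs and resistance forms}, Publ. Res. Inst. Math. Sci. 40 (2004), 793--818.

\bibitem{Ku89} S. Kusuoka, \emph{Dirichlet forms on fractals and products of random matrices}, Publ. Res. Inst. Math. Sci. 25 (1989), 659--680.

\bibitem{Li97} P. Li, \emph{Harmonic sections of polynomial growth}, Math. Res. Lett. 4 (1997), 35--44.

\bibitem{Mc72} A. McIntosh, \emph{On the comparability of $A^{1/2}$ and $A^{\ast1/2}$}, Proc. Amer. Math. Soc. 32 (1972), 430--434.

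\bibitem{Mc86} A. McIntosh, \emph{Operators which have an $H_\infty$ functional calculus}, Proc. Centre Math. Anal. Austral. Nat. Univ. 14 (1986), 210--231.

\bibitem{Mo12} A.J. Morris, \emph{The Kato square root problem on submanifolds}, J. Lond. Math. Soc. 86 (2012), 879--910.

\bibitem{NPTV} F. Nazarov, G. Pisier, S. Treil, A. Volberg, \emph{Sharp estimates in vector Carleson imbedding theorem and for vector paraproducts}, J. Reine Angew. Math. 542 (2002), 147--171.

\bibitem{Ny26} K. Nystr\"om, \emph{The kinetic Kato square root problem}, arXiv:2611.03104.

\bibitem{Tu63} W.T. Tutte, \emph{How to draw a graph}, Proc. London Math. Soc. 13 (1963), 743--767.

\bibitem{Wh48} G.T. Whyburn, \emph{On $n$-arc connectedness}, Trans. Amer. Math. Soc. 63 (1948), 452--456.

\end{thebibliography}

\end{document}
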